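\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\renewenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\square$\vskip.5cm}
\newenvironment{proofof}{\noindent}{\hfill$\square$\vskip.5cm}

\newcommand{\Prob}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\dbl}{\rightrightarrows}
\newcommand{\off}{\text{ off }}
\newcommand{\eps}{\varepsilon}

\title{Critical amplitudes for percolation\\ under the triangle condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

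\begin{document}
\maketitle

\begin{abstract}
We prove that the percolation probability has a right derivative at
$p_c$ on every unimodular transitive graph that satisfies the triangle
condition, and in particular on $\Z^d$ for $d\ge 11$. More generally,
the magnetization satisfies the mean-field equation of state, with
relative error tending to zero, on both sides of the critical point.
Along the way we construct the incipient infinite cluster on all such
graphs. The main step is convergence to equilibrium for the cluster
seen from its pivotal edges, which we obtain by coupling weighted
paths with different histories.

\medskip
\noindent {\bf Keywords:} Percolation, critical amplitude, incipient
infinite cluster, coupling
\end{abstract}

\section{Introduction}

In this paper, we study Bernoulli bond percolation near its critical
point, on graphs where the critical exponents take their mean-field
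values.

Our starting point is the theorem of Barsky and Aizenman \cite{BA} and
Hara and Slade \cite{HS90} that, on $\Z^d$ with $d$ large, the ratio
$\theta(p)/(p-p_c)$ stays between two positive constants as
$p\downarrow p_c$. To our knowledge, it has remained open whether this
ratio converges. Exact asymptotics in high dimensions are usually
derived from the lace expansion, whose diagrams are finite only for
$p\le p_c$. We prove that the limit exists, using no expansion and no
diagrammatic assumption above $p_c$.

The method comes from Vermesi's work \cite{V} on intersection
exponents for random walks on cylinders, which builds on Lawler,
Schramm and Werner \cite{LSW}. There a half-infinite path is weighted
by the probability that another path avoids it. Attaching the same
continuation to two histories shows that the weighted path forgets its
past, uniformly over all histories that can be avoided. The resulting
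invariant measure turns estimates up to constants into exact
asymptotics. We carry out this program for the path of pivotal edges
of a percolation cluster.

\subsection{Mean-field percolation}
Let $G$ be an infinite, connected, simple graph of finite degree
$\Delta$, with a root $o$. We assume that its automorphism group
$\Gamma$ is transitive and \emph{unimodular}, meaning that the mass
transport principle
\[\sum_x F(o,x)=\sum_x F(x,o)\]
holds for all $\Gamma$-invariant $F\ge0$. Every Cayley graph has these
properties.

Each edge is open with probability $p$, independently of the others,
and $\Cl$ is the open cluster of $o$. For $h>0$, let
\[\theta(p)=\Prob_p\{|\Cl|=\infty\},\qquad \chi(p)=\E_p|\Cl|,\qquad
M(p,h)=1-\E_p\big[e^{-h|\Cl|}\big],\]
and set $M(p,0)=\theta(p)$. The function $M$ is the
\emph{magnetization}. To interpret it, add a vertex $\g$, and join it
to each vertex of $G$ by a \emph{ghost edge} that is open with
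probability $1-e^{-h}$. Paths may end at $\g$ but do not pass through
it. When $h=0$, a path to $\g$ means an infinite simple path. In both
cases $M=\Prob\{o\lr\g\}$.

Write $\tau(x,y)=\Prob_{p_c}\{x\lr y\}$. Throughout the paper we
assume the \emph{triangle condition} of Aizenman and Newman \cite{AN}:
\begin{equation}\label{triangle}
\nabla:=\sum_{x,y}\tau(o,x)\tau(x,y)\tau(y,o)<\infty .
\end{equation}
It holds on $\Z^d$ for $d\ge11$, and on sufficiently spread-out
lattices for $d>6$ \cite{HS90,FH}. It also follows from the inequality
$p_c<p_{2\to2}$, which the recent preprint \cite{OAI} establishes for
all nonamenable transitive graphs.

We need only the following known facts about the phase transition:
\begin{equation}\label{known}
\chi(p)<\infty\ \text{ for }p<p_c,\qquad
c\sqrt h\le M(p_c,h)\le C\sqrt h\ \text{ for }0<h\le1 .
\end{equation}
The first statement and the lower bound go back to Aizenman and Barsky
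\cite{AB}. The upper bound uses \eqref{triangle} and is due to Barsky
and Aizenman \cite{BA}. For transitive graphs, see \cite{Sch,Koz,H1}.
In particular, $\theta(p_c)=0$ and $\chi(p_c)=\infty$.

More is known on high-dimensional lattices when $p\le p_c$. Hara and
Slade \cite{HS00} proved by the lace expansion that $M(p_c,h)/\sqrt h$
converges, and the expansion also gives the amplitude of $\chi$; see
\cite{HH} for a survey. The incipient infinite cluster, introduced by
Kesten \cite{K86} in the plane, was constructed in high dimensions by
van der Hofstad and J\'arai \cite{HJ}. More general conditionings are
treated in \cite{CCHS}, and a two-sided version in \cite{CFHJ}. For
long-range models, Hutchcroft \cite{H3} obtains critical asymptotics
by turning differential inequalities into approximate equalities, as
we will also do. Above $p_c$, large finite clusters are understood up
to constants when $p_c<p_{2\to2}$ \cite{H2}. That paper also discusses
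the obstacles on $\Z^d$.

\subsection{Summary of results}
Limits as $(p,h)\to(p_c,0)$ are always taken over pairs with
$M(p,h)>0$. This includes the case $h=0$, $p\downarrow p_c$. We first
construct the incipient infinite cluster from \eqref{triangle} alone.

\begin{theorem}\label{iic}
As $(p,h)\to(p_c,0)$, the law of the configuration on $G$, conditioned
on $o\lr\g$, converges weakly to a probability measure $\Q$.
\end{theorem}

A \emph{history} is a pair $(A,e)$, where $A$ is a finite connected
subgraph and $e=(e^-,e^+)$ is a directed edge with $e^-\in A$ and
$e^+\notin A$. For $p>p_c$, we say that the history is
\emph{$\delta$-nice} if
\[\Prob_p\{e^+\lr\infty\off A\}\ge\delta\,\theta(p),\]
where ``off $A$'' means that no vertex of $A$ is used. To
\emph{continue} the history, condition percolation on this event, and
let $Z$ be the union of $A$, $e$ and the cluster of $e^+$ off $A$. Put
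$e_0=e$, and let $e_1,e_2,\dots$ be the successive pivotal edges for
$e^+\lr\infty$ off $A$. There may be only finitely many.

Let $B_R(x)$ be the ball of radius $R$ in $G$. A $\Gamma$-invariant
function $f(Z,e)$ of a subgraph and one of its directed edges is
\emph{local}, with range $R\ge1$, if it depends only on $e$ and on the
component of $e$ in $Z\cap B_R(e^+)$. Local functions are bounded.

\begin{theorem}\label{coupling}
There is a probability measure $\pi$ on pairs $(Z,e)$ with the
following property. For every local $f$ and all $\delta,\eta>0$, there
exist $k\ge1$ and $p_0>p_c$ such that, for $p\in(p_c,p_0)$, the
continuation of any $\delta$-nice history satisfies
\[e_{k-1}\text{ exists}\qquad\text{and}\qquad
\Big|\frac1k\sum_{j=0}^{k-1}f(Z,e_j)-\pi(f)\Big|\le\eta\]
with probability at least $1-\eta$.
\end{theorem}

No assumption is made on the size or shape of $A$. This uniformity is
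what allows us to work above $p_c$, where we know almost nothing about
the histories that occur. In \cite{V}, loss of memory comes from a
Harnack inequality on the finite cross-sections of the cylinder. Here
it comes from \eqref{triangle}, together with Hopf's comparison of
forward and backward ergodic averages \cite{Hopf}. Unlike \cite{V}, we
obtain no rate of convergence.

Our main result is proved in Section \ref{sec:amp}.

\begin{theorem}\label{main}
There are constants $a,b\in(0,\infty)$ such that
\[\theta(p)\sim\frac ab\,(p-p_c)\quad\text{as }p\downarrow p_c,\qquad
\chi(p)\sim\frac1{a(p_c-p)}\quad\text{as }p\uparrow p_c,\]
and, as $(p,h)\to(p_c,0)$,
\begin{equation}\label{state}
M(p,h)\sim\frac{a(p-p_c)+\sqrt{a^2(p-p_c)^2+4bh}}{2b}.
\end{equation}
\end{theorem}

It follows that large finite clusters have the same asymptotic size
distribution on the two sides of $p_c$.

\begin{corollary}\label{tail}
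For all real $t$ and all $\lambda>0$,
\[\lim_{\eps\downarrow0}\frac1\eps\,
\Prob_{p_c+t\eps}\{\lambda\eps^{-2}\le|\Cl|<\infty\}
=\frac1{2\sqrt{\pi b}}\int_\lambda^\infty x^{-3/2}e^{-a^2t^2x/(4b)}\,dx .\]
In particular, $\Prob_{p_c}\{|\Cl|\ge n\}\sim(\pi bn)^{-1/2}$. (In
these two formulas $\pi$ is the number.)
\end{corollary}

The plan for Theorem \ref{main} is as follows. As one moves along the
pivotal edges for $o\lr\g$, the sequence ends when two disjoint
connections to $\g$ appear. We show that this happens at a rate of
approximately $M\varphi$, where $\varphi$ is a local function. For
$p\le p_c$ this leads to differential equations that determine the
scaling limit of $M$. Analytic continuation in $p$ then gives the
upper bound on $\theta$. For $p>p_c$ we can only bound the rate from
above. By Theorem \ref{coupling}, this is enough for a sharp lower
bound on the number of pivotal edges, and hence on $\theta'$.

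\subsection{Notation and standard tools}
We write $B_R=B_R(o)$ and $M_h=\partial M/\partial h$. The size $|A|$
of a subgraph is its number of vertices. By a \emph{pivotal edge} for
$x\lr\g$ we mean an open edge of $G$ that lies on every open path from
$x$ to $\g$, directed away from $x$. We write $x\dbl\g$ if there are
two edge-disjoint open paths from $x$ to $\g$. The \emph{blob} of $x$
in a subgraph is its $2$-edge-connected component. A \emph{ray} is an
infinite simple path. The constants $c$ and $C$ may differ from one
occurrence to the next.

We use freely the Harris inequality, the BK inequality
$\Prob(E\circ E')\le\Prob(E)\Prob(E')$ for increasing events, and
Russo's formula; see \cite[Chapter 2]{Gr}. For rays, BK follows by
truncation. The Harris inequality gives
\begin{equation}\label{harris}
\tau(x,z)\le p_c^{-d(x,y)}\tau(y,z).
\end{equation}
Since $\theta(p_c)=0$, we have $\Prob_{p_c}\{x\lr B_R^c\}\to0$ as
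$R\to\infty$, and therefore $\Prob_p\{x\lr y\}\to\tau(x,y)$ as
$p\to p_c$. Since $\chi(p_c)=\infty$, truncating $|\Cl|$ shows that
$h=o(M)$ as $(p,h)\to(p_c,0)$. Also $M\to0$ in this limit, and
$hM_h\le M$ by concavity.

\section{Weighted clusters}

\subsection{Limiting weights}
We begin by listing the properties that any limit of
$M^{-1}\Prob$ should have.

\begin{definition}
A \emph{weight} is a $\Gamma$-invariant measure $\nu$ on the
configurations $\omega$ that have an infinite cluster, such that:
\begin{itemize}
\item[(W1)] for each finite set $F$ of edges, $\nu$ is the product of
$\Prob_{p_c}$ on $F$ and a measure on the remaining coordinates;
\item[(W2)] $\nu(\{x\lr\infty\}\circ E)\le\Prob_{p_c}(E)$ for every
vertex $x$ and every union $E$ of increasing cylinder events.
\end{itemize}
\end{definition}

By (W2), $\nu\{x\lr\infty\}\le1$, so weights are $\sigma$-finite. By
(W1), changing finitely many edges preserves null sets.

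\begin{lemma}\label{limit}
Every sequence $(p_n,h_n)\to(p_c,0)$ has a subsequence along which,
for some weight $\nu$,
\begin{equation}\label{conv}
M^{-1}\,\Prob\{E,\ x\lr\g\off F\}\to\nu\{E,\ x\lr\infty\off F\}
\end{equation}
for all cylinder events $E$ on $G$, vertices $x$ and finite sets $F$
of edges. In particular, $\nu\{o\lr\infty\}=1$.
\end{lemma}

\begin{proof}
For a finite vertex set $W$, the measure
$M^{-1}\Prob\{\omega\in\cdot\,,\,W\lr\g\}$ has mass at most $|W|$.
Pass to a subsequence along which it converges weakly, for every $W$,
to a measure $\nu_W$.

For $x\in W$, compare the events $\{x\lr\g\off F\}$ and
$\{W\lr\g,\ x\lr B_R^c\off F\}$. If only the first occurs, a ghost
edge at $B_R$ is open. If only the second occurs, then a vertex of $W$
or an endpoint of $F$ is joined to $\g$ off $F$, disjointly from
$x\lr B_R^c$. So the symmetric difference has probability at most
\[h|B_R|+(|W|+2|F|)\,M\,\Prob\{x\lr B_R^c\}.\]
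Divide by $M$, and let $n\to\infty$ and then $R\to\infty$. It follows
that, on $\{W\lr\g\}$, any Boolean combination of cylinder events and
events $\{x\lr\g\off F\}$ with $x\in W$ has the expected limit under
$\nu_W$, with $\infty$ in place of $\g$.

Hence $\nu_W$ is carried by $\{W\lr\infty\}$, and for $W'\subset W$
its restriction to $\{W'\lr\infty\}$ is $\nu_{W'}$. The increasing
limit $\nu$ of the $\nu_W$ is $\Gamma$-invariant and satisfies
\eqref{conv}. If $W$ contains the endpoints of $F$, then $\{W\lr\g\}$
does not depend on the edges in $F$, which gives (W1). If $E$ is an
increasing cylinder event, then $\{x\lr\g\}\circ E$ is a Boolean
combination as above, and BK gives (W2). The general case of (W2)
follows by monotone convergence.
\end{proof}

Apply (W2) to $E=\{y\lr B_R^c\}$ and let $R\to\infty$. This shows that
every weight is carried by the set $\Omega_1$ of configurations that
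contain an open ray, but no two edge-disjoint ones. This set is stable
under finite changes.

Each $\omega\in\Omega_1$ has a unique infinite cluster $I(\omega)$.
For $x\in I(\omega)$, Menger's theorem gives an infinite sequence
$d_1,d_2,\dots$ of pivotal edges for $x\lr\infty$. Let $H_j$ be the
finite cluster of $x$ that remains when $d_j$ is removed. The $H_j$
increase to $I(\omega)$. Thus, up to a shift of indices, the tail of
the sequence $(d_j)$ does not depend on $x$, and it is not affected by
finite changes of $\omega$. The \emph{backbone} of $x$ is the union of
the open rays from $x$.

\begin{lemma}\label{separation}
Let $\nu$ and $\nu'$ be weights. For $\nu\otimes\nu'$-almost every
$(\omega,\omega')$, every $x'\in I(\omega')$ and every $R$, only
finitely many vertices of the backbone of $x'$ in $\omega'$ are within
distance $R$ of $I(\omega)$.
\end{lemma}

\begin{proof}
By (W2) and BK,
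\[\nu'\{z'\text{ is in the backbone of }x'\}\le\tau(x',z'),\qquad
\nu\{x,z\in I\}\le\sum_w\tau(x,w)\tau(w,z).\]
By \eqref{triangle} and \eqref{harris}, the product of these bounds is
summable over the pairs $z,z'$ with $d(z,z')\le R$. This proves the
claim on each of the events $\{x\in I(\omega),\,x'\in I(\omega')\}$.
\end{proof}

\subsection{Gluing two clusters}
Fix nonzero weights $\nu,\nu'$. Given $(\omega,\omega')$, let
$I=I(\omega)$, and let $I'$ be the infinite cluster of $\omega'$ off
$I$. By Lemma \ref{separation}, $I'$ exists almost everywhere. We say
that the pair \emph{can be glued} if some edge $e$ has $e^-\in I$ and
$e^+\in I'$. Almost every pair can be glued after a finite change of
$\omega'$: take a shortest path in $G$ from $I$ to $I'$, and open all
its edges but the first. Define the nonzero, $\Gamma$-invariant
measure
\[\Pi=\sum_e\nu\otimes\nu'\big\{e^-\in I,\ e^+\in I',\
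(I\cup e\cup I',e)\in\cdot\,\big\}.\]
Then $0<\Pi\{e^+=o\}\le\Delta$, and we let
$\pi=\Pi(\,\cdot\mid e^+=o)$.

In the graph $Z=I\cup e\cup I'$, the edges whose removal leaves two
infinite components form a two-sided infinite sequence. We direct them
all as $e$ is directed. Let $T$ be the invertible map that moves the
mark $e$ to the next edge of this sequence.

\begin{lemma}\label{stationary}
The map $T$ preserves $\pi$ on the $\sigma$-algebra of
$\Gamma$-invariant events.
\end{lemma}

\begin{proof}
We first show that $T$ preserves $\Pi$. Fix a finite connected
subgraph $D$, an edge $e$ entering $D$ and an edge $e'$ leaving $D$,
such that $e^+$ and $e'^-$ are in the same blob of $D$. Let $J$ be the
infinite cluster of $\omega$ off $D$, and let $J'$ be that of
$\omega'$ off $J\cup D$. Neither depends on the edges touching $D$.
Fix all other edges, and suppose that $e^-\in J$ and $e'^+\in J'$. Let
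$n_1$ be the number of edges of $G$ between $D$ and $J$. Let $n_2$ be
the number of edges that touch $D$ but not $J$, other than $e'$ and
the edges of $D$. Let $n_3$ be the number of edges of $D$. Put
$Z=J\cup e\cup D\cup e'\cup J'$.

Gluing produces $(Z,e)$ exactly when the $n_1$ edges are closed in
$\omega$, while in $\omega'$ the edges of $D\cup e'$ are open and the
$n_2$ edges are closed. It produces $(Z,e')$ exactly when, in
$\omega$, the edges of $e\cup D$ are open and the other $n_1+n_2$
edges touching $D$ are closed. By (W1), both events have conditional
probability $p_c^{n_3+1}(1-p_c)^{n_1+n_2}$. Summing over $(e,D,e')$
proves that $\Pi$ is invariant.

For $\Gamma$-invariant $f\ge0$, now apply mass transport to
$F(x,y)=\Pi[f\circ T;\,e^+=x,\,e'^+=y]$, where $e'$ is the edge after
$e$. This gives $\pi(f\circ T)=\pi(f)$.
\end{proof}

\subsection{Invariant measure: proof of Theorem \ref{iic}}

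\begin{proposition}\label{hopf}
The measure $\pi$ does not depend on $\nu$ and $\nu'$, and $T$ is
ergodic. For every weight $\nu$ and every local $f$,
\begin{equation}\label{average}
\lim_{k\to\infty}\frac1k\sum_{j=1}^kf(I(\omega),d_j)=\pi(f)
\qquad\text{for $\nu$-almost every }\omega .
\end{equation}
\end{proposition}

\begin{proof}
Let $f^+(\omega)$ be the upper limit of the averages in
\eqref{average}. Define $f^-(\omega)$ in the same way, with each $d_j$
reversed. Neither function is affected by finite changes of $\omega$.

Consider a glued pair. By Lemma \ref{separation}, beyond some pivotal
edge the backbone of $e^+$ in $\omega'$ stays away from $I$, at a
distance greater than the range of $f$. From there on, $Z$ and
$\omega'$ have the same pivotal edges, and $f$ takes the same values
at them. So the forward ergodic average of $f$ at $(Z,e)$ is
$f^+(\omega')$. Exchanging the configurations in Lemma
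\ref{separation}, we see that the backward average is $f^-(\omega)$.
By Lemma \ref{stationary} and Birkhoff's theorem, the two averages
agree almost everywhere. Thus
\[f^+(\omega')=f^-(\omega)\]
for almost every pair that can be glued. After a finite change of
$\omega'$, the same holds for almost every pair.

By Fubini's theorem, both sides are almost everywhere equal to one
constant, which must be $\pi(f)$. The left side does not involve $\nu$
and the right side does not involve $\nu'$, so the constant depends on
neither. Applying this to $-f$ as well gives \eqref{average}. The
measure $\pi$ is invariant under the stabilizer of $o$, so it is
determined by its integrals of local functions. These functions are
dense among the $\Gamma$-invariant functions in $L^1(\pi)$, and their
ergodic averages are constant. Hence $T$ is ergodic.
\end{proof}

\begin{proofof}{\bf Proof of Theorem \ref{iic}:}
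By Lemma \ref{limit}, it is enough to show that only one weight gives
mass one to $\{o\lr\infty\}$. Suppose that $\nu_1\ne\nu_2$ both do.
The positive and negative parts $\nu^\pm$ of $\nu_1-\nu_2$, defined on
each set $\{W\lr\infty\}$ with $W$ finite, are then nonzero and
mutually singular weights.

By (W1), under any weight the edges not touching $I$ are, given $I$,
independent with parameter $p_c$. So the distributions of $I$ under
$\nu^+$ and $\nu^-$ are also mutually singular. But when $\pi$ is
constructed from $(\nu,\nu')$, the law of the part of $Z$ behind $e$
is absolutely continuous with respect to the distribution of $I$ under
$\nu$. Taking $\nu=\nu^+$ and $\nu=\nu^-$ contradicts Proposition
\ref{hopf}.
\end{proofof}

From now on $\nu=\nu'$ is this unique weight, so that \eqref{conv}
holds without passing to a subsequence, and $\Q$ is the restriction of
$\nu$ to $\{o\lr\infty\}$. For any set $A$ of vertices, let
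\[K(A,x)=\nu\{x\lr\infty\off A\}\in[0,1].\]

\section{Convergence of Markov chains}

\subsection{The Markov chain of histories}\label{sec:chain}
Let $d_j$ be the pivotal edges for $o\lr\infty$, and let $H_j$ be the
finite side of $d_j$. Each pair $(H_j,d_j)$ is a history, and it
determines the earlier ones. For a possible value $(H,d)$, the event
$\{(H_j,d_j)=(H,d)\}$ is the intersection of a cylinder event on the
edges touching $H$ with the event $\{d^+\lr\infty\off H\}$.

Under $\Q$, the histories therefore form a Markov chain, in which the
probability of this cylinder event is multiplied by the weight
$K(H,d^+)$. Under $\Prob_p(\,\cdot\mid o\lr\infty)$ with $p>p_c$, the
chain may stop after finitely many steps. Given that it reaches
$(H,d)$, the cluster of $o$ is a continuation of $(H,d)$.

\subsection{Preliminary estimates}
In this subsection we work under $\Q$. We show that if the chain
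avoids a set $A$, then it is rarely close to $A$.

Fix $R\ge1$ and put $d_0^+=o$. Let $\beta_j$ be the blob of $d_j^+$,
and let $U_j=\beta_j\cup B_R(d_j^+)$. A vertex $z$ is
\emph{$L$-accessible} from $(H,d)$ if there is a simple path $P$ in
$G$ from $d^+$ to $z$, of length at most $L$ and avoiding $H$, such
that
\[K\big(H\cup(P\setminus\{z\}),z\big)\ge1/L.\]
An index $j>L$ is \emph{$L$-regular} if $|\beta_j|\le L$ and each
$z\in U_j$ is $L$-accessible from $(H_i,d_i)$ for some
$i\in[j-L,j]$.

\begin{lemma}\label{regular}
There are numbers $\kappa_L\to0$ such that, $\Q$-almost surely,
\[\limsup_{k\to\infty}\frac1k\sum_{j<k}|\beta_j|\,
1_{\{j\text{ is not $L$-regular}\}}\le\kappa_L .\]
\end{lemma}

\begin{proof}
Take $(Z,e)$ with law $\pi$, and read it backwards, from $I'$ towards
$I$. This gives edges $\tilde d_i$, $i\in\Z$, where $\tilde d_0$ is
the reversal of $e$. Let $\tilde H_i$ be the infinite side behind
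$\tilde d_i$. We define $\tilde\beta_j$ and regularity for this
sequence as above, for all $j\in\Z$, and put
\[\kappa_L=\pi\big[\,|\tilde\beta_0|\,;\ 0\text{ is not $L$-regular}\big].\]
Enlarging $H$ only makes accessibility harder. So a far index that is
regular in $Z$ is also regular in $I(\omega)$. For almost every
$\omega$, the set of $\omega'$ that can be glued to it has positive
measure. The stated bound thus follows from the ergodic theorem. It
remains to show that $\kappa_L\to0$.

First, blobs have finite mean size under $\pi$. Suppose that
$o\lr\infty$ and that $z$ is in the blob of $o$. Take two
edge-disjoint paths from $o$ to $z$, and let $x$ be the last vertex on
them of a ray from $o$. Then
\[\{o\lr z\}\circ\{o\lr x\}\circ\{x\lr z\}\circ\{x\lr\infty\}\]
occurs. By (W2), $\Q[|\beta_0|]\le\nabla$. The blob of $e^+$ in $Z$ is
contained in its blob in $\omega'$, so
$\pi[|\tilde\beta_0|]<\infty$ by stationarity.

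By dominated convergence, it now suffices to prove that, $\pi$-almost
surely, each vertex $z$ is $L$-accessible from
$(\tilde H_i,\tilde d_i)$ for some $i\le0$ and some $L$.

Take two further configurations $\omega_1,\omega_2$. On a set of
positive $\nu\otimes\nu$-measure they contain rays $\rho_1,\rho_2$
from $z$ that share no other vertex. Indeed, take a pair that can be
glued along an edge with head $z$, and open that edge in $\omega_1$.
By Lemma \ref{separation}, both rays meet $I(\omega')$ in a finite
set. As $i\to-\infty$, the sets $\tilde H_i\subset I(\omega')$
decrease to the empty set. So, for $-i$ large, $\tilde H_i$ misses
both rays, and also misses some simple path from $\tilde d_i^+$ to
$z$. Follow this path until it first meets one of the rays, and then
follow that ray back to $z$. Call the resulting path $P$. The other
ray avoids $\tilde H_i\cup(P\setminus\{z\})$. There are countably many
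pairs $(i,P)$, so $K(\tilde H_i\cup(P\setminus\{z\}),z)>0$ for one of
them.
\end{proof}

For a set $A$ of vertices, let $\sigma_A$ be the first $j\ge1$ such
that $o$ is not joined to $d_j^+$ off $A$, and let
\[D_k(A)=\sum_{j<k}|\beta_j|\,1_{\{U_j\cap A\ne\emptyset\}}.\]

\begin{lemma}\label{contacts}
For every $\eta>0$,
$\displaystyle\lim_{k\to\infty}\sup_A\Q\{\sigma_A>k,\ D_k(A)>\eta k\}=0$.
\end{lemma}

\begin{proof}
Choose $L$ with $\kappa_L<\eta/2$. Call $i\ge1$ \emph{dangerous} if
$i<\sigma_A$ and some $z\in A$ is $L$-accessible from $(H_i,d_i)$.
This event is determined by $(H_i,d_i)$. Given such a history, choose
$z$ and a corresponding path $P$. Consider the event that
\begin{itemize}
\item the edges of $P$ are open,
\item all other edges touching $P\setminus\{z\}$ but not $H_i$ are
closed,
\item $z\lr\infty$ off $H_i\cup(P\setminus\{z\})$.
\end{itemize}
By (W1), and since $K\le1$, this event has conditional probability at
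least $c_L=(p_c(1-p_c)^\Delta)^L/L$. When it occurs, the edges of $P$
are the next pivotal edges, and so $\sigma_A\le i+L$. Therefore
\[\sum_i\Q\{i\text{ is dangerous}\}\le
c_L^{-1}\sum_i\Q\{i<\sigma_A\le i+L\}\le L/c_L .\]
If $j<\sigma_A$ is $L$-regular and $U_j$ meets $A$, then some
$i\in[j-L,j]$ is dangerous. So, on $\{\sigma_A>k\}$, the expected
contribution of the regular indices to $D_k(A)$ is at most
$L^2(L+1)/c_L$, for all $k$ and $A$. Apply Markov's inequality to this
contribution, and Lemma \ref{regular} to the remaining indices.
\end{proof}

\subsection{Coupling of weighted paths: proof of Theorem \ref{coupling}}
We may assume that $e^+=o$. We use one configuration $\omega$ to run
two chains. The first has no history, and follows the pivotal edges
$d_j$ for $o\lr\infty$. The second has history $(A,e)$, and follows
the pivotal edges $e_j$ for $o\lr\infty$ off $A$.

Let $R$ be the range of $f$, and let $\eta'>0$. Say that $\omega$ is
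\emph{bad} if $d_k$ does not exist, or if
\[\Big|\frac1k\sum_{j=1}^{k-1}f(\Cl,d_j)-\pi(f)\Big|>\eta',\]
or if $\sigma_A>k$ and $D_k(A)>\eta'k$. By \eqref{average} and Lemma
\ref{contacts}, we can fix $k>1/\eta'$ such that
$\Q\{\text{bad}\}\le\delta\eta/2$ for all $A$.

Consider the random variable that records $(H_k,d_k)$ and the states
of the edges within distance $R+1$ of $H_k$. It takes a cemetery value
if $d_k$ does not exist. For each $A$, it determines whether $\omega$
is bad. Its values other than the cemetery are countable in number,
they carry all the mass of $\Q$, and each corresponds to a cylinder
event intersected with $\{o\lr\infty\}$. By Theorem \ref{iic}, its law
under $\Prob_p(\,\cdot\mid o\lr\infty)$ thus converges in total
variation as $p\downarrow p_c$. Hence there is $p_0>p_c$ such that
\[\Prob_p\{\text{bad},\ o\lr\infty\}\le\delta\eta\,\theta(p)
\qquad\text{for all $A$ and all }p\in(p_c,p_0).\]
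If $(A,e)$ is $\delta$-nice, its continuation is then bad with
probability at most $\eta$.

Suppose that $o\lr\infty$ off $A$ and that $\omega$ is not bad. Then
$\sigma_A>k$, so $D_k(A)\le\eta'k$. The edges $d_1,\dots,d_k$ all
belong to the second chain. Any other edge of that chain between $e_0$
and $d_k$ lies in a blob $\beta_j$, $j<k$, that meets $A$, and such a
blob contains at most $|\beta_j|$ of them. So there are at most
$\eta'k$ extra edges. Moreover, $f(Z,d_j)=f(\Cl,d_j)$ unless $U_j$
meets $A$, which happens for at most $\eta'k$ indices $j<k$. The
averages of $f$ along the two chains therefore differ by at most
$C\eta'\sup|f|$. Taking $\eta'$ small completes the proof.
\hfill$\square$

\section{Critical amplitudes}\label{sec:amp}

\subsection{Sums over pivotal edges}
Let $h>0$. For a $\Gamma$-invariant function $f$, bounded or
nonnegative, put
\[\Lambda(f)=\sum_e\E\big[f(\Cl,e);\ e\text{ is pivotal for }o\lr\g\big].\]
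Russo's formula gives $p\,\partial_pM=\Lambda(1)$. (It passes to
infinite volume because a cluster of size $n$ has no open ghost edge
with probability $e^{-hn}$.) Use mass transport to move the root to
$e^+$, and then condition on the cluster behind $e$. We get
\begin{equation}\label{transport}
\Lambda(f)=\frac p{1-p}\sum_{e:\,e^+=o}\E\otimes\E'
\Big[|A|e^{-h|A|}f(A\cup e\cup A',e);\ o\lr\g\off A\text{ in }\omega'\Big].
\end{equation}
Here $A$ is the cluster of $e^-$ in $\omega$, and $A'$ is the cluster
of $o$ off $A$ in an independent configuration $\omega'$. The event is
empty if $o\in A$. In particular, near $(p_c,0)$,
\begin{equation}\label{burgers}
\partial_pM\le C_0MM_h\le C_0M^2/h .
\end{equation}

The next lemma controls the distant parts of $A$ and $A'$.

\begin{lemma}\label{far}
There are numbers $\rho(R)\to0$ with the following property. Let
$p\le p_c$ and $x\in B_1$, and consider percolation on any subgraph of
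$G$. If $X$ is the cluster of $x$, and $X_R$ is its cluster within
$B_R$, then
\[\E\Big[\sum_{z\in X\setminus X_R}\tau(o,z);\ x\lr\g\Big]\le\rho(R)M.\]
\end{lemma}

\begin{proof}
If $x\lr\g$ and $z\in X\setminus X_R$, there is a vertex $w$ such that
$\{w\lr\g\}$ occurs disjointly from the event $E_R(w,z)$ that a simple
open path from $x$ to $z$ visits $w$ and leaves $B_R$. So the left
side is at most $M\sum_{w,z}\Prob_{p_c}(E_R(w,z))\tau(o,z)$. Each term
tends to zero as $R\to\infty$, and is at most
$\tau(x,w)\tau(w,z)\tau(o,z)$. Apply dominated convergence.
\end{proof}

We can now define the first constant of Theorem \ref{main}:
\[a=\Pi\{e^+=o\}/(1-p_c)>0.\]

\begin{proposition}\label{pivotal}
Let $f$ be local. As $(p,h)\to(p_c,0)$ with $p\le p_c$,
\[\Lambda(f)=p_c\,a\,\pi(f)\,MM_h+o(M^2/h).\]
\end{proposition}

\begin{proof}
We first claim that, for every cylinder event $E$,
\begin{equation}\label{sizebias}
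\E\big[|\Cl|e^{-h|\Cl|};E\big]=\Q(E)M_h+o(M/h).
\end{equation}
Let $\psi(h)=\E[(1_E-\Q(E))(1-e^{-h|\Cl|})]$. Theorem \ref{iic} gives
$\psi=o(M)$. Since $x^2e^{-x}\le2(1-e^{-x})$, we have
$|\psi''|\le2M(p,h)/h^2$ on $[h,\infty)$. For $0<\eta<1$, Taylor's
formula gives
\[|\psi'(h)|\le\frac{|\psi(h)|+|\psi(h+\eta h)|}{\eta h}+\frac{\eta M}h.\]
As $M(p,h+\eta h)\le2M(p,h)$ and $\eta$ is arbitrary, \eqref{sizebias}
follows.

Let $R$ exceed the range of $f$, and let $A_R$ be the cluster of $e^-$
within $B_R$. In \eqref{transport}, replace $A$ by $A_R$ everywhere
except in the factor $|A|e^{-h|A|}$. Given $A$, the expectation over
$\omega'$ changes by at most
\[C_f\,M\sum_{z\in A\setminus A_R}\tau(o,z).\]
This is clear if some such $z$ is within the range of $f$ from $o$.
Otherwise a change requires a simple path from $o$ to $\g$ through
such a $z$, and we use BK. Since
$|A|e^{-h|A|}\le(1-e^{-h|A|})/h$, Lemma \ref{far} bounds the total
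error by $C_f\,\rho(R)M^2/h$.

For fixed $R$, sum over the finitely many values of $A_R$. Apply
\eqref{sizebias} to $\omega$ and \eqref{conv} to $\omega'$. The
modified expression equals
$\frac{p_c}{1-p_c}\ell_RMM_h+o(M^2/h)$, where $\ell_R$ is defined like
$\Pi[f;e^+=o]$, with $I$ replaced by the cluster of $e^-$ within
$B_R$, on the event $e^-\in I$. These clusters increase to $I$. By
K\"onig's lemma, the events that $o\lr\infty$ off them decrease to
$\{o\lr\infty\off I\}$. Hence
$\ell_R\to\Pi[f;e^+=o]=(1-p_c)\,a\,\pi(f)$.
\end{proof}

\subsection{The branching rate}
Following Aizenman and Barsky \cite{AB}, we decompose $\{o\lr\g\}$
according to the last pivotal edge. For $h>0$, let
\[Y=\sum_e\Prob\{e\text{ is pivotal for }o\lr\g,\ e^+\dbl\g\}.\]
If $o\lr\g$, then by Menger's theorem exactly one of the following
holds: $\Cl$ has a single open ghost edge, or $o\dbl\g$, or a unique
edge is counted by $Y$. Therefore
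\begin{equation}\label{lastpivotal}
M=(e^h-1)M_h+Y+O(M^2).
\end{equation}

\begin{proposition}\label{branching}
For each $\eta>0$ there is a local function
$\varphi=\varphi_\eta\ge0$ such that the following hold for all
$(p,h)$ close enough to $(p_c,0)$.
\begin{itemize}
\item[(i)] For every history $(A,e)$, with $A'$ the cluster of $e^+$
off $A$,
\[\Prob\{e^+\dbl\g\off A\}\le
M\,\E\big[\varphi(A\cup e\cup A',e);\ e^+\lr\g\off A\big]+\eta M^2 .\]
\item[(ii)] If $p\le p_c$, then $Y\ge M\Lambda(\varphi)-\eta M^3/h$.
\end{itemize}
\end{proposition}

Note that (i) also holds for $p>p_c$.

\medskip
\begin{proof}
We choose large radii $r_1<r_2<R<L$, in this order. In this proof
$v=e^+$, and all balls are centered at $v$. Given $(Z,e)$, let $S$ be
the component of $e$ in $Z\cap B_R$, and let $\beta$ be the blob of
$v$ in $S$. An edge $(x,y)$ of $G$ is \emph{admissible} if
$\beta\subset B_{r_2}$, $x\in\beta$ and $y\notin S$. Define
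\[\varphi(Z,e)=\frac{p_c}{2(1-p_c)}\sum_{(x,y)\text{ admissible}}K(S,y).\]
There are finitely many possible pairs $(S,y)$, so \eqref{conv} gives,
uniformly,
\begin{equation}\label{Kapprox}
\Prob\{y\lr\g\off S\}=M\,(K(S,y)+o(1)).
\end{equation}

\emph{Exceptional events for (i).} Delete the vertices of $A$. On the
event $v\dbl\g$, choose edge-disjoint simple open paths
$\gamma_1,\gamma_2$ from $v$ to $\g$. We discard the following four
possibilities, whose probabilities are bounded by BK.
\begin{enumerate}
\item There are $x,y\in B_L\setminus B_{r_1}$ for which
\[\{v\lr x\}\circ\{x\lr y\}\circ\{y\lr v\}\circ\{x\lr\g\}\circ\{y\lr\g\}\]
occurs. As there are finitely many pairs, the probability is at most
\[M^2\Big(\sum_{x,y\notin B_{r_1}}\tau(v,x)\tau(x,y)\tau(y,v)+o(1)\Big).\]
\item The event
$\{B_{r_1}\lr\g\}\circ\{B_{r_1}\lr\g\}\circ\{B_{r_1}\lr B_{r_2}^c\}$
occurs. The probability is at most
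$|B_{r_1}|^2M^2\,\Prob\{B_{r_1}\lr B_{r_2}^c\}$.
\item Some $\gamma_i$ visits $B_R$ after leaving $B_L$. The
probability is at most $|B_R|M^2\,\Prob\{v\lr B_L^c\}$.
\item A ghost edge at $B_L$ is open. One of the two paths does not use
it, so the probability is at most $|B_L|hM=o(M^2)$.
\end{enumerate}
Choose $r_1$, then $r_2$, and, once $R$ has been fixed below, $L$. For
$(p,h)$ close to $(p_c,0)$, the total is then at most $\eta M^2/2$.

Suppose that none of the four occurs. We claim that the blob $\beta$
of $v$ in the open subgraph of $B_L$ is contained in $B_{r_2}$. Let
$\gamma_i'$ be the part of $\gamma_i$ after its last visit to
$B_{r_1}$. Let $X$ be the set of vertices that can be reached from
$B_{r_1}$ by an open path which never crosses an edge of $\gamma_1'$
or $\gamma_2'$ in the forward direction. If $X\not\subset B_{r_2}$,
augmenting the flow $\gamma_1'+\gamma_2'$ along such a path produces
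the second event. So $X\subset B_{r_2}$.

Every open edge leaving $X$ is crossed outwards by some $\gamma_i'$.
Neither path can then re-enter $X$, so there are exactly two such
edges, one on each $\gamma_i$. If $\beta\not\subset X$, their outer
endpoints are joined by a simple open path in $B_L\setminus X$. Let
$x$ be the last vertex of this path on $\gamma_1$, and let $y$ be its
first vertex on $\gamma_2$ from $x$ onwards. Then the first event
occurs. This proves the claim.

\emph{Proof of (i).} Still outside the four events, let $(x_i,y_i)$ be
the first edge of $\gamma_i$ that leaves $\beta$. These are two
distinct bridges of the open subgraph of $B_L$. Close $(x_2,y_2)$, and
let $S'$ be the cluster of $v$ within $B_R$ in the new configuration.
The blob of $v$ in $S'$ is still $\beta$. The part of $\gamma_2$ from
$y_2$ onwards avoids $S'$: it stays beyond the bridge until it leaves
$B_L$, and it does not visit $B_R$ afterwards. So, in the new
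configuration, $(x_2,y_2)$ is admissible and the event
\[\{v\lr\g\off A\}\circ\{y_2\lr\g\off A\cup S'\}\]
occurs. The same is true with the two paths exchanged.

Closing an edge multiplies probabilities by $(1-p)/p$. Condition on
$S'$ and apply BK to the edges not yet revealed. The vertices of $S$
lie in $A\cup S'$, so we obtain
\[2\Big(\Prob\{v\dbl\g\off A\}-\frac{\eta M^2}2\Big)\le\frac p{1-p}\,
\E\Big[\sum_{(x,y)\text{ admissible}}\Prob'\{y\lr\g\off S\};\
v\lr\g\off A\Big],\]
where $\Prob'$ refers to an independent configuration. Now (i) follows
from \eqref{Kapprox}.

\emph{Proof of (ii).} Let
\[Y'=\frac p{2(1-p)}\sum_e\sum_{(x,y)}\Prob\{e\text{ is pivotal for }o\lr\g,\
(x,y)\text{ is admissible},\ y\lr\g\off\Cl\}.\]
Given $\Cl$ and its ghost edges, BK shows that the last connection has
probability at least
\[\Prob'\{y\lr\g\off S\}-M\sum_{z\in\Cl\setminus S}\tau(y,z).\]
By \eqref{harris}, $\tau(y,z)\le C(r_2)\tau(v,z)$. To sum the error,
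use \eqref{transport}, and apply Lemma \ref{far} once to $A$ and once
to $A'$. Together with \eqref{Kapprox} and \eqref{burgers}, this gives
\[Y'\ge M\Lambda(\varphi)-\big(C(r_2)\rho(R)+o(1)\big)M^3/h .\]
Fix $R>r_2+1$ such that $C(r_2)\rho(R)\le\eta/2$.

In a configuration counted by $Y'$, open the edge $(x,y)$. Then $e$ is
still pivotal. The blob of $v$ now has two disjoint connections to
$\g$, so $v\dbl\g$, and the new configuration is counted by $Y$. In
it, $(x,y)$ is a bridge that leaves the blob of $v$ from a point of
$B_{r_2}$, with an open ghost edge beyond it. There are at most
$C(r_2)$ such bridges. There are at most two, unless three disjoint
paths beyond $e$ join $B_{r_2}$ to $\g$. Conditioning on the cluster
behind $e$, we see that this last case contributes at most
$C(r_2)M_hM^3=o(M^3/h)$. Hence $Y'\le Y+o(M^3/h)$, which proves (ii).
\end{proof}

Put $b_\eta=p_c\,a\,\pi(\varphi_\eta)$. For $h>0$, sum (i) over the
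possible clusters behind $e$, each with the probability that it
occurs, has no open ghost edge, and is followed by the open edge $e$.
These probabilities add up to at most $CM_h$, so
$Y\le M\Lambda(\varphi_\eta)+C\eta M^3/h$. Combining this with (ii),
\eqref{lastpivotal} and Proposition \ref{pivotal}, we find that, as
$(p,h)\to(p_c,0)$ with $p\le p_c$,
\begin{align}
\partial_pM&=aMM_h+o(M^2/h),\label{eq1}\\
\big|M-hM_h-b_\eta M^2M_h\big|&\le(C\eta+o(1))M^3/h+CM^2 .\label{eq2}
\end{align}
Here $C$ does not depend on $\eta$.

\subsection{Analyticity and the scaling function}
Let $m_\eps(t,s)=\eps^{-1}M(p_c+t\eps,s\eps^2)$.

\begin{proposition}\label{scaling}
The limit $b=\lim_{\eta\to0}b_\eta$ exists and lies in $(0,\infty)$.
Locally uniformly in $t\in\mathbb{R}$ and $s>0$,
\[\lim_{\eps\downarrow0}m_\eps(t,s)=\frac{at+\sqrt{a^2t^2+4bs}}{2b}.\]
\end{proposition}

\begin{proof}
We begin with the extrapolation bound of \cite{BA}: near $(p_c,0)$,
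\begin{equation}\label{extrap}
M(p_1,h_1)\le C\big(\sqrt{h_1}+|p_1-p_c|\big).
\end{equation}
For $p_1\le p_c$ this follows from \eqref{known}. For $p_1>p_c$, let
$\lambda$ be the right side, and let
$y(p)=M(p,h_1+C_0\lambda(p_1-p))$. If $C$ is large, then
$y(p_c)\le\lambda$ by \eqref{known}. By \eqref{burgers},
$y'\le C_0M_h\,(y-\lambda)$, so $y(p_1)\le\lambda$.

Next we let the parameters be complex, in the spirit of \cite{K81}.
We have
\[M(z,h)=(e^h-1)\sum_{n\ge1}e^{-hn}\,\Prob_z\{|\Cl|\ge n\}.\]
Exploring the cluster decides whether $|\Cl|\ge n$ after at most
$\Delta n$ edges. Sum over the outcomes of this exploration. For
complex $z$, the polynomial $\Prob_z\{|\Cl|\ge n\}$ then satisfies
\[\big|\Prob_z\{|\Cl|\ge n\}\big|\le(|z|+|1-z|)^{\Delta n}\,
\Prob_{p'}\{|\Cl|\ge n\},\qquad p'=\frac{|z|}{|z|+|1-z|}.\]
Near $p_c$ we have $|z|+|1-z|\le\exp(C_1(\Im z)^2)$. Consider the
convex domain
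\[\mathcal U=\{(t,s)\in\mathbb{C}^2:\Re s>2\Delta C_1(\Im t)^2\}.\]
Let $z=p_c+t\eps$ and $h=s\eps^2$, with $(t,s)$ in a compact subset of
$\mathcal U$ and $\eps$ small. Then $p'=p_c+O(\eps)$, and
\eqref{extrap} gives
\[|M(z,h)|\le C\,\frac{|h|}{\Re h}\,M(p',\Re h/2)=O(\eps).\]
By Montel's theorem, every sequence $\eps\to0$ has a subsequence along
which $m_\eps$ converges locally uniformly on $\mathcal U$, together
with its derivatives, to an analytic function $m$.

By \eqref{eq1} and \eqref{eq2}, for $t\le0$, $s>0$ and every $\eta$,
\[m_t=a\,m\,m_s,\qquad|m-sm_s-b_\eta m^2m_s|\le C\eta\,m^3/s .\]
By \eqref{known}, $c\sqrt s\le m(0,s)\le C\sqrt s$. So $m$ and $m_s$
are both positive at some point $(0,s_0)$. At this point, the second
relation shows that $b_\eta$ converges to a finite limit $b$. The
numbers $b_\eta$ do not depend on the subsequence, so neither does
$b$.

We now have $m-sm_s=bm^2m_s$ for $t\le0$. By analyticity, both
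differential equations hold on all of $\mathcal U$. Where $m>0$, the
second one says that $s/m-bm$ does not depend on $s$. For $t=0$,
letting $s\to0$ shows that this quantity vanishes. Hence
$b=s/m(0,s)^2>0$. Near $(0,s_0)$ we can thus write
$s=bm^2+\gamma(t)m$, with $\gamma(0)=0$. Differentiating in $s$ and in
$t$ gives $m_t=-\gamma'(t)\,m\,m_s$, so $\gamma(t)=-at$. The identity
$bm^2-atm=s$ therefore holds near $(0,s_0)$, and so on all of
$\mathcal U$. For real arguments $m$ is its nonnegative root.
\end{proof}

\subsection{The percolation probability}

\begin{proofof}{\bf Proof of Theorem \ref{main}:}
\emph{Upper bound on $\theta$.} For each $s>0$ we have
$\theta(p_c+\eps)/\eps\le m_\eps(1,s)$. Let $\eps\to0$ and then
$s\to0$. By Proposition \ref{scaling},
\[\limsup_{p\downarrow p_c}\frac{\theta(p)}{p-p_c}\le\frac ab .\]

\emph{Lower bound on $\theta$.} Fix $\delta\in(0,1)$, and let
$\varphi=\varphi_{\delta^2}$. As $\varphi$ is bounded, Theorem
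\ref{coupling} gives a $k$ such that, for $p>p_c$ close to $p_c$, the
continuation of any $\delta$-nice history satisfies
\begin{equation}\label{block}
\E\Big[\sum_{j<k:\ e_j\text{ exists}}\varphi(Z,e_j)\Big]
\le k\,(\pi(\varphi)+\delta).
\end{equation}
Take $h=0$, and write $\theta=\theta(p)$. Let $\hat\Prob$ and
$\hat\E$ refer to percolation conditioned on $o\lr\infty$, and let $N$
be the number of pivotal edges. We will bound $\hat\E N$ from below,
so we may assume that it is finite.

Let $\F_j$ be generated by the first $j$ steps of the chain of Section
\ref{sec:chain}, and let $\varphi_j=\varphi(\Cl,d_j)$. On
$\{N\ge j\}$,
\[\hat\Prob\{N=j\mid\F_j\}
=\frac{\Prob'\{d_j^+\dbl\infty\off H_j\}}{\Prob'\{d_j^+\lr\infty\off H_j\}}.\]
If $(H_j,d_j)$ is not $\delta$-nice, this is at most $\delta\theta$ by
BK. If it is $\delta$-nice, this is at most
$\theta(\hat\E[\varphi_j\mid\F_j]+\delta)$ by Proposition
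\ref{branching}(i). Also $\hat\Prob\{N=0\}\le\theta$ by BK. Summing
over $j$ gives
\begin{equation}\label{hazard}
1-\theta\le\delta\theta\,\hat\E N+\theta\,
\hat\E\Big[\sum_{j=1}^N\varphi_j1_{\{(H_j,d_j)\text{ is $\delta$-nice}\}}\Big].
\end{equation}

We cover the nice indices by blocks of length $k$. The first block
starts at the first nice index, and each later block starts at the
first nice index not yet covered. The starting points are stopping
times, and there are at most $N/k+1$ of them. By \eqref{block}, the
last expectation in \eqref{hazard} is at most
$(\pi(\varphi)+\delta)(\hat\E N+k)$. Since $k$ is fixed and
$\theta\to0$,
\[\liminf_{p\downarrow p_c}\ \theta\,\hat\E N\ge\frac1{\pi(\varphi)+2\delta}.\]

For an arbitrary increasing event, Russo's formula holds as a lower
bound on the right derivative \cite[Section 2.4]{Gr}. So
$\theta'(p)\ge\theta\,\hat\E N/p$ wherever $\theta$ is differentiable.
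As $\theta$ is nondecreasing, $\theta(p)\ge\int_{p_c}^p\theta'$, and
thus
\[\liminf_{p\downarrow p_c}\frac{\theta(p)}{p-p_c}
\ge\frac1{p_c(\pi(\varphi)+2\delta)}=\frac a{b_{\delta^2}+2p_ca\delta}.\]
Letting $\delta\to0$ gives $a/b$, which matches the upper bound.

\emph{The susceptibility.} By \eqref{eq1},
$\partial_p(h/M)=-a\,hM_h/M+o(1)$. Integrate from $p_1$ to
$p_2\in(p_1,p_c)$, and let $h\to0$. Then $M/h\to\chi$, and
$hM_h/M\to1$ boundedly. So
\[\frac1{\chi(p_1)}-\frac1{\chi(p_2)}=(a+o(1))(p_2-p_1)\]
as $p_1\uparrow p_c$, uniformly in $p_2$. Let $p_2\uparrow p_c$.

\emph{The equation of state.} Take a sequence $(p,h)\to(p_c,0)$, and
put $\eps=\max\{|p-p_c|,\sqrt h\}$. We may assume that $h/\eps^2$
converges. If its limit is positive, \eqref{state} follows from
Proposition \ref{scaling}. Otherwise we may assume that $p=p_c+\eps$
throughout or that $p=p_c-\eps$ throughout. For fixed $s>0$,
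monotonicity and concavity in $h$ eventually give, respectively,
\[\theta(p)\le M(p,h)\le M(p,s\eps^2),\qquad
\frac{M(p,s\eps^2)}{s\eps^2}\le\frac{M(p,h)}h\le\chi(p).\]
Let $\eps\to0$ and then $s\to0$. We get $M\sim a\eps/b$ in the first
case and $M\sim h/(a\eps)$ in the second. Both agree with
\eqref{state}.
\end{proofof}

\begin{proofof}{\bf Proof of Corollary \ref{tail}:}
Let $u_\eps(\lambda)$ be the expression under the limit. By Theorem
\ref{main}, for $s>0$,
\begin{align*}
s\int_0^\infty e^{-s\lambda}u_\eps(\lambda)\,d\lambda
&=m_\eps(t,s)-\frac{\theta(p_c+t\eps)}\eps
\ \longrightarrow\ \frac{\sqrt{a^2t^2+4bs}-a|t|}{2b}\\
&=\frac1{2\sqrt{\pi b}}\int_0^\infty(1-e^{-sx})\,x^{-3/2}e^{-a^2t^2x/(4b)}\,dx .
\end{align*}
The functions $u_\eps$ are nonincreasing and the proposed limit is
continuous. The continuity theorem for Laplace transforms therefore
gives convergence at every $\lambda>0$. For the last statement, take
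$t=0$, $\lambda=1$ and $\eps=n^{-1/2}$.
\end{proofof}

\end{document}
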